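\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Tr}{Tr}

\title{Dyson's threefold way for explicit\\ magnetic Laplacians on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We exhibit magnetic Laplacians on a flat two-dimensional torus, with coefficients in closed form, whose eigenvalue spacings are distributed exactly as in Dyson's circular ensembles. The orthogonal, unitary and symplectic laws occur for three values of an Aharonov--Bohm phase, and the magnetic flux fixes the size of the ensemble. No randomness or genericity is involved. The proof rests on a matrix Bohr--Sommerfeld rule and on the Lindemann--Weierstrass theorem.
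\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Level statistics on the circle}\label{sec:circle}
For $\beta\in\{1,2,4\}$, Dyson's circular ensemble consists of $m$ random points $z_1,\dots,z_m$ of the unit circle, with joint density proportional to
\begin{equation}\label{dyson}
\prod_{i<j}|z_i-z_j|^\beta .
\end{equation}
The three values of $\beta$ correspond to the three possible behaviours under time reversal \cite{Dyson1,Dyson2}. Let $U$ be Haar distributed in $\mathrm U(N)$ and let $\Theta$ be an antiunitary map of $\C^N$. The eigenvalues of $U$ follow \eqref{dyson} with $(\beta,m)=(2,N)$. If $\Theta^2=1$, those of $U\Theta U^{-1}\Theta^{-1}$ follow it with $(\beta,m)=(1,N)$. If $\Theta^2=-1$, they are double and follow it with $(\beta,m)=(4,N/2)$.

Unrolling the circle gives a stationary point process of density one,
\[
\Xi_{\beta,m}:=\big\{t\in\R:\ e^{2\pi it/m}\in\{z_1,\dots,z_m\}\big\}.
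\]
We write $\mu_{\beta,m}$ for its spacing law, that is, the expected empirical distribution of the $m$ gaps in a period. As $m\to\infty$, these laws converge to the spacing laws of the Gaussian orthogonal, unitary and symplectic ensembles \cite{Mehta}.

Bohigas, Giannoni and Schmit \cite{BGS} conjectured that random matrix statistics govern the spectrum of an individual chaotic system. Behind their conjecture lies a more basic problem: to write down an elliptic operator on a compact manifold whose spacings can be proved to follow a random matrix law. We solve this problem for the circular laws, in each of the three symmetry classes.

\subsection{The operators and the main results}
Fix an even integer $N\ge2$ and set
\[
F(s):=e^{\cos2\pi s}\sin(\sin2\pi s)=\sum_{j\ge1}\frac{\sin 2\pi js}{j!}.
\]
For $\alpha\in\R$, let $\cL_\alpha$ be the operator
\begin{equation}\label{example}
\cL_\alpha:=(-i\partial_1+Nx_2)^2+\Big(-i\partial_2-\frac N2F(x_2)\sin x_1\Big)^2
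\end{equation}
acting on functions on $\R^2$ which satisfy
\begin{equation}\label{bc}
u(x_1+2\pi,x_2)=e^{i\alpha}u(x),\qquad u(x_1,x_2+1)=e^{i(1-Nx_1)}u(x).
\end{equation}
This is a magnetic Laplacian on $\R^2/(2\pi\Z\times\Z)$. Its field $N(1+\frac12F(x_2)\cos x_1)$ is positive and has flux $2\pi N$. Let $\lambda_1\le\lambda_2\le\cdots$ be its eigenvalues. Weyl's law gives $\lambda_j\sim2j$.

When $\alpha\in\{0,\pi\}$, the antiunitary map
\begin{equation}\label{Theta}
\Theta u(x):=\overline{u(x_1+\pi,-x_2)}
\end{equation}
preserves \eqref{bc}, commutes with $\cL_\alpha$ and satisfies $\Theta^2=e^{i\alpha}$. In particular $\lambda_{2j-1}=\lambda_{2j}$ when $\alpha=\pi$. We define the normalised levels $\ell_j$ and the pair $(\beta,m)$ as follows:
\[
\begin{array}{c|ccc}
 &\alpha=0&\alpha=1&\alpha=\pi\\ \hline
\ell_j&\lambda_j/2&\lambda_j/2&\lambda_{2j}/4\\
(\beta,m)&(1,N)&(2,N)&(4,N/2)
\end{array}
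\]

\begin{theorem}\label{main}
Let $N\ge2$ be even and $\alpha\in\{0,1,\pi\}$. If $\tau$ is uniformly distributed in $[0,T]$, the point process $\sum_j\delta_{\ell_j-\tau}$ converges in law to $\Xi_{\beta,m}$ as $T\to\infty$. Moreover,
\[
\frac1J\sum_{j\le J}\delta_{\ell_{j+1}-\ell_j}\longrightarrow\mu_{\beta,m}
\qquad\text{weakly as }J\to\infty .
\]
\end{theorem}

For instance, when $N=2$, the spacings of $\cL_0$ and $\cL_1$ have the densities $\frac\pi4\sin\frac{\pi s}2$ and $\sin^2\frac{\pi s}2$ on $[0,2]$. When $N=4$, those of $\cL_\pi$ have the density $\frac43\sin^4\frac{\pi s}2$. Letting $N\to\infty$ after $J\to\infty$ gives the GOE, GUE and GSE laws.

We know of no earlier explicit elliptic differential operator on a compact manifold for which any of these laws has been proved. The theorem does not settle the conjecture of \cite{BGS} for chaotic billiards or negatively curved surfaces. The geodesic flow here is integrable, we claim nothing about the ergodicity of the magnetic flow, and the Gaussian laws appear only in the limit of large flux.

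The same proof shows that a spacing law exists for a whole class of fields, without exception.

\begin{proposition}\label{trig}
Consider a magnetic Laplacian on a line bundle over any flat two-dimensional torus. If its field is a positive trigonometric polynomial, the empirical distribution of the gaps $\lambda_{j+1}-\lambda_j$ converges weakly to a probability measure.
\end{proposition}

\subsection{A short history of the problem}

\subsubsection{The chaotic framework}
Rudnick \cite{Rudnick} observed that the conjecture of \cite{BGS} had not been proved in a single case. He obtained the GOE variance of smooth linear statistics on average over hyperbolic surfaces of large genus. Moy \cite{Moy} studies smooth statistics for random perturbations of Schr\"odinger operators near Anosov energy levels. These results involve random operators and do not resolve individual gaps.

Over function fields, Katz and Sarnak \cite{KS} deduce spacing laws from the equidistribution of matrices of fixed size, and then let the size grow. Our double limit has the same form. The effect of a reflection combined with complex conjugation on level statistics was pointed out by Robnik and Berry \cite{RB}. Symplectic statistics without spin were predicted by Joyner, M\"uller and Sieber \cite{JMS}.

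\subsubsection{The magnetic framework}
For a constant field on a torus, the spectrum consists of equally spaced Landau levels of multiplicity $N$. The eigenfunctions are Berezin--Weil--Zak transforms of Hermite functions, see \cite{Folland,BF}. The earlier work closest to our setting is that of Morin and Rivi\`ere \cite{MR}, who prove quantum unique ergodicity for variable fields under a control condition which holds for positive fields; see also \cite{Lechaux}. They show that the field slowly rotates the momentum, and that near a rational direction only the average of the field along that direction matters. We rely on this picture, and on a version of the magnetic Weyl calculus that they use. The integrals \eqref{dk} below also arise as wave invariants in the work of Eskin and Ralston \cite{ER}.

\subsubsection{Sketch of the proof}
At energy $R^2$, a state carries an amplitude in $\C^N$ while its momentum turns. Whenever the momentum crosses a rational direction, this amplitude is multiplied by a unitary matrix whose phases have size $\sqrt R$. This is a quantum form of passage through resonance \cite[Chapter 6]{AKN}. The product $M(R)$ over a full turn acts as a transfer operator in the sense of \cite{Bogomolny}, and locates all the eigenvalues outside a set of density zero.

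As for quantum graphs \cite{BG}, the average over the energy replaces an average over the phases. Matrices attached to neighbouring directions are diagonal in bases related by a discrete Fourier transform, so $M(R)$ resembles the composed ensembles of \cite{PZK}. The operator \eqref{example} is designed so that infinitely many directions contribute, and so that transcendence rules out the unwanted relations between their phases.

\subsection{Layout and notation}
Section \ref{sec:basic} defines $M(R)$ and states the quantisation rule, which is proved in Section \ref{sec:rule}. Section \ref{sec:main} contains the proofs of Theorem \ref{main} and Proposition \ref{trig}. The appendices gather classical asymptotics and a bound for exponential sums.

We write $k\wedge\xi=k_1\xi_2-k_2\xi_1$ and $\nabla^\perp=(-\partial_2,\partial_1)$. The polar angle of $\xi$ is $\theta$, and $\langle f\rangle$ is the mean of a periodic function. The symbols $\lesssim$ and $\asymp$ hide constants which may depend on the operator. Finally, $X=\tO(R^s)$ means that $\|X\|\lesssim_\eps R^{s+\eps}$ for every $\eps>0$, uniformly in all auxiliary indices.

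\section{Notation and basic properties}\label{sec:basic}

\subsection{Magnetic Laplacians and the decomposition of $L^2$}
Let $\T=\R^2/\Lambda$, let $\Lambda^*=\{k:k\cdot\Lambda\subset2\pi\Z\}$ and put $e_k(x)=e^{ik\cdot x}$. Let $H$ be the Laplacian of a unitary connection on a line bundle over $\T$, with smooth field $B>0$ and flux $2\pi N$. Until Section \ref{sec:main}, $N$ is any positive integer. After a dilation, $\langle B\rangle=1$ and $\T$ has area $2\pi N$. Write $B=1+\Delta\psi$ with $\langle\psi\rangle=0$. Then
\[
H=|P-a|^2,\qquad a=\nabla^\perp\psi,\qquad [P_1,P_2]=i,\qquad Pe_k=e_k(P+k),
\]
where $P$ is the momentum operator of a connection with constant field $1$.

These relations show that the unitary operators $w_k:=e_ke^{ik\wedge P}$ commute with $P$ and satisfy
\begin{equation}\label{ccr}
w_kw_l=e^{ik\wedge l/2}w_{k+l}.
\end{equation}
By the Stone--von Neumann theorem, the space of $L^2$ sections is therefore a tensor product $L^2(\R)\otimes V$, where $P$ acts irreducibly on the first factor, $w_k$ acts on the second, and
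\begin{equation}\label{factor}
e_k=e^{-ik\wedge P}\otimes w_k .
\end{equation}
The Berezin--Weil--Zak transform makes this decomposition and \eqref{factor} explicit; see \cite[Theorem 2.1 and the proof of Proposition 3.4]{BF}.

On the first factor, $|P|^2$ is a harmonic oscillator. We fix normalised eigenvectors $h_n$, with eigenvalues
\[
R_n^2:=2n+1,\qquad n\ge0.
\]
Weyl's law gives $\dim V=N$. If $k,l$ is a positively oriented basis of $\Lambda^*$, then $w_kw_l=\omega w_lw_k$ with $\omega=e^{2\pi i/N}$. In a suitable orthonormal basis of $V$, the operators $w_k$ and $w_l$ are then scalar multiples of
\begin{equation}\label{clock}
\sum_{q\in\Z/N\Z}\omega^qE_{q,q}\qquad\text{and}\qquad\sum_{q\in\Z/N\Z}E_{q+1,q},
\end{equation}
where the $E_{q,q'}$ are the elementary matrices.

\subsection{The monodromy matrix}
For a primitive vector $k\in\Lambda^*$, put
\[
\psi_k:=\sum_{p\ne0}\widehat\psi(pk)e_{pk},\qquad a_k:=\nabla^\perp\psi_k,\qquad H_k:=|P-a_k|^2 .
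\]
We have $\Delta\psi_k(x)=G_k'(k\cdot x)$ for a unique $2\pi$-periodic function $G_k$ of mean zero. The function $1+G_k'$ is an average of $B$ along closed geodesics, so $\min B\le1+G_k'\le\max B$. Hence $t\mapsto t+G_k(t)$ is a diffeomorphism. The derivative of its inverse has the Fourier coefficients
\begin{equation}\label{dk}
d_k(p):=\frac1{2\pi}\int_0^{2\pi}e^{-ip(t+G_k(t))}\,dt .
\end{equation}
They are $O(|pk|^{-r})$ for every $r$ when $p\neq0$. With principal powers, define
\begin{equation}\label{Dk}
S_k(z):=\sqrt{2\pi}\sum_{p\ne0}\frac{d_k(p)}{(-ip|k|)^{3/2}}\,z^p,
\qquad
D_k(R):=\exp\Big(i\sqrt R\,S_k\big(e^{-i|k|R}w_k\big)\Big).
\end{equation}
The function $S_k$ is real on the unit circle, so $D_k(R)$ is unitary. The \emph{monodromy matrix} is
\[
M(R):=\prod_{k\ \mathrm{primitive}}D_k(R),
\]
where $\arg k\in[0,2\pi)$ increases from left to right. The product converges because $\sum_k\|S_k\|_\infty<\infty$.

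For $M\in\mathrm U(V)$, let $Z(M)$ be the set of real solutions of $\det(1-e^{i\pi t}M)=0$, counted with multiplicity. It has period $2$, with $N$ points in each period.

\begin{theorem}[Quantisation rule]\label{rule}
Let $B$ be smooth and positive, with $\langle B\rangle=1$. For every $\phi\in C_c(\R)$,
\[
\lim_{T\to\infty}\frac1T\sum_{n\le T}\Big|\Tr\phi(H-R_n^2)-\sum_{t\in Z(M(R_n))}\phi(t)\Big|=0 .
\]
\end{theorem}

\subsection{Symbolic calculus}
Our symbols are functions on $\T\times\R^2$ which depend on a large parameter $R$. Let $\cA$ be the algebra of symbols
\[
f(x,\xi)=\sum_{l\in\Lambda^*}e_l(x)\int e^{i\eta\cdot\xi}\,dm_l(\eta)
\quad\text{with}\quad
\sum_l\int(1+|l|+|\eta|)^r\,d|m_l|=\tO(1)\ \text{ for all }r.
\]
We define $\Op(f)$ by replacing $e^{i\eta\cdot\xi}$ with $e^{i\eta\cdot P/R}$. Let $\cS\subset\cA$ consist of the smooth symbols which are supported in a fixed ball in $\xi$ and whose derivatives of each order are $\tO(1)$. The analogous functions of $x$ and of a single linear coordinate of $\xi$ also belong to $\cA$.

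\begin{lemma}\label{calculus}
For $f,g\in\cA$ we have $\Op(f)=\tO(1)$ and
\[
\Op(f)\Op(g)=\Op(fg)+\tO(R^{-1}),\qquad \Op(f)^*=\Op(\bar f)+\tO(R^{-1}).
\]
Let $f\in\cS$. Then $\|\Op(f)\|\lesssim\|f\|_{C^5}$, and $\|\Op(f)\|\lesssim1$ if $0\le f\le1$. If $b$ is a real divergence-free trigonometric polynomial whose degree and coefficients are $\tO(1)$, then
\begin{align}
|P-b|^2\Op(f)&=\Op\big((R\xi-i\nabla_x-b)^2f+i\partial_\theta f\big)+\tO(R^{-1}),\label{left}\\
\Op(f)|P-b|^2&=\Op\big(|R\xi-b|^2f+2i\nabla_\xi f\cdot\nabla_x(b\cdot\xi)-i\partial_\theta f\big)+\tO(R^{-1}).\label{right}
\end{align}
Finally, if $f\in\cS$ does not depend on $x$, then
\begin{equation}\label{mean}
(\Op(f)h_n,h_n)=\frac1{2\pi}\int_0^{2\pi}f(\cos\theta,\sin\theta)\,d\theta+\tO(R^{-1}),\qquad R=R_n .
\end{equation}
\end{lemma}

\begin{proof}
The norm of $\Op(f)$ is at most $\sum_l\|m_l\|$, which is $O(\|f\|_{C^5})$ on $\cS$. The product and adjoint rules follow from
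\[
e^{i\eta\cdot P/R}e_l=e^{i\eta\cdot l/R}e_le^{i\eta\cdot P/R},\qquad
e^{i\eta\cdot P/R}e^{i\eta'\cdot P/R}=e^{-i\eta\wedge\eta'/2R^2}e^{i(\eta+\eta')\cdot P/R}.
\]
If $0\le f\le1$, apply these rules to $f^2+(2-g)^2=4$, where $g=2-\sqrt{4-f^2}\in\cS$. This gives $\|\Op(f)\|\le2+o(1)$. The same two relations give the exact formulas
\[
P\Op(f)=\Op\Big(\big(R\xi-i\nabla_x-\tfrac i{2R}\nabla^\perp_\xi\big)f\Big),\qquad
\Op(f)P=\Op\Big(\big(R\xi+\tfrac i{2R}\nabla_\xi^\perp\big)f\Big)
\]
and $\Op(f)e_l=\Op\big(e_lf(x,\xi+l/R)\big)$. Since $\xi\cdot\nabla_\xi^\perp=-\partial_\theta$, we obtain \eqref{left}. For \eqref{right}, write $|P-b|^2=|P|^2-2b\cdot P+|b|^2$ and expand $f(x,\xi+l/R)$ to first order, with a remainder in $R^{-2}\cS$. Lastly, \eqref{mean} follows from \eqref{hilb}, because $J_0(|\eta|)$ is the mean of $e^{i\eta\cdot\xi}$ over the unit circle.
\end{proof}

\section{Proof of the quantisation rule}\label{sec:rule}

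In this section $R=R_n\to\infty$, and a vector is called \emph{negligible} if it is $\tO(R^{-1/4})$.

\subsection{Truncation of the field}
Since $\psi$ is smooth, we can choose $K=K(R)\to\infty$ with
\[
K=\tO(1)\qquad\text{and}\qquad\sum_{|l|>K}|l|^2|\widehat\psi(l)|\le R^{-3}.
\]
We remove from $\psi$ the frequencies $|l|>K$. This changes $Hu$ by $o(1)$ whenever $\|u\|\lesssim1$ and $\|Pu\|\lesssim R$, as holds for any normalised quasimode at energy $R^2+O(1)$.

It also changes $M(R)$ by $o(1)$. Indeed, for $|k|\le K$, the coefficient $d_k(p)$ changes by $O(\min(1,|p|R^{-3}))$, so $S_k$ changes by $O(R^{-3/2})$. For $|k|>K$, we use $|d_k(p)|\le\|G_k'\|_\infty$, which holds because $(1+G_k')e^{-ip(t+G_k)}$ has mean zero.

Until the end of Section \ref{sec:quasi}, all objects refer to the truncated field. The derivatives of $\psi$ and of the $\psi_k$ remain uniformly bounded, and $1+G_k'\asymp1$.

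\subsection{Passage through one resonance}
Let $k$ be primitive with $|k|\le K$, and put $\nu=k/|k|$. Where $\nu\cdot\xi\ne0$, set
\[
\Phi_k(x,\xi):=\frac{\nu\wedge\xi}{\nu\cdot\xi}\Big(\psi_k(x)+\tfrac12\langle|a_k|^2\rangle\Big).
\]
Note that $\Phi_{-k}=\Phi_k$. The first factor is $\tan(\theta-\arg k)$. The vector $\nabla\psi_k$ is parallel to $\nu$, and $a_k$ is its rotation by a right angle. Therefore
\begin{equation}\label{transport}
\xi\cdot\nabla_x\Phi_k=\xi\cdot a_k,\qquad
\big\langle|\nabla_x\Phi_k-a_k|^2\big\rangle=2\langle\partial_\theta\Phi_k\rangle .
\end{equation}
Let $U_k:=\{\xi:\frac34\le\nu\wedge\xi\le\frac54\}$.

\begin{lemma}\label{passage}
Let $\gamma^+\in V$ be a unit vector and let $\gamma^-:=D_k(R)^{-1}\gamma^+$. There is a smooth section $v$, with $\|v\|\lesssim1$, such that the following holds for every $f\in\cS$ supported in $\T\times U_k$ and every $\delta\in(0,\frac1{10})$ with $\delta^{-1}=\tO(1)$.
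\begin{enumerate}
\item[(a)] The vector $\Op(f)(H_k-R^2)v$ is negligible.
\item[(b)] If $\pm\nu\cdot\xi\ge\delta$ on the support of $f$, then $\Op(f)v-\Op(fe^{i\Phi_k})(h_n\otimes\gamma^\pm)$ is negligible.
\item[(c)] If $f=f(\xi)$, $0\le f\le1$ and $\int_0^{2\pi}f(\cos\theta,\sin\theta)\,d\theta\le\delta$, then $\|\Op(f)v\|\lesssim\delta^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By linearity we may assume that $w_k\gamma^+=e^{i\varphi}\gamma^+$. Put $S:=S_k(e^{i(\varphi-|k|R)})$. Realise the first tensor factor so that $\nu\wedge P=y$, $\nu\cdot P=i\partial_y$, and $h_n$ is the usual Hermite function. By \eqref{factor}, a periodic function of $k\cdot x$ acts on $L^2(\R)\otimes\gamma^+$ as the same function of $\varphi-|k|y$. On this subspace,
\[
H_k=-\partial_y^2+Y(y)^2,\qquad Y(y):=y-g(y),\qquad g(y):=|k|^{-1}G_k(\varphi-|k|y).
\]
Here $Y'\asymp1$, the derivatives of $g$ are uniformly bounded, $\partial_y\psi_k=-g$ and $\langle g^2\rangle=\langle|a_k|^2\rangle$.

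\smallskip
\emph{Step 1: construction of $v$ and proof of \textup{(a)}.}
We use Langer's turning point approximation \cite[Chapter 11]{Olver}. Define $y_+=R+O(1)$ by $Y(y_+)=R$, and put $s=y_+-y$. For $R/4\le y\le2R$,
\[
Q:=R^2-Y^2=Rs\,q(s),\qquad q(s)=\Big(1+\frac{g(y)-g(y_+)}s\Big)\frac{R+Y(y)}R\asymp1 .
\]
The first two derivatives of $q$ are $O((1+|s|)^{-1})$. The same is then true of
\[
q_1(s):=\frac32\int_0^1\sqrt{r\,q(rs)}\,dr\asymp1 .
\]
The function $z:=R^{1/3}s\,q_1^{2/3}$ satisfies $z(\partial_sz)^2=Q$ and $\partial_sz=R^{1/3}q^{1/2}q_1^{-1/3}$. Put $b:=(\partial_sz)^{-1/2}$ and $v_0:=\sqrt2\,b\Ai(-z)$. Airy's equation and \eqref{airy} give
\begin{equation}\label{v0}
(H_k-R^2)v_0=-\frac{b''}b\,v_0,\qquad \Big|\frac{b''}b\Big|\lesssim\frac1{1+|s|},\qquad |v_0|\lesssim(R|s|)^{-1/4}.
\end{equation}
Thus $(H_k-R^2)v_0$ is $O(R^{-1/4})$ in $L^2(R/4,2R)$. Choose $\kappa\in C_c^\infty(\frac14,2)$ equal to $1$ on $[\frac12,\frac32]$, and set
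\[
v:=e^{-i\sqrt RS/2}\,\kappa(y/R)\,v_0\otimes\gamma^+ .
\]
Then $\|v\|\lesssim1$. On the support of $\kappa'(y/R)$ we have $|v_0'|\lesssim R^{1/2}$. So $[H_k,\kappa(y/R)]v_0$ is bounded in $L^2$, and it vanishes for $y/R\in[\frac12,\frac32]$. By the product rule, its image under $\Op(f)$ is negligible. This proves (a).

\smallskip
\emph{Step 2: the phase of $v_0$.}
Let $R/2\le y\le(1-\delta^2/16)R$, and put
\[
p_0(y):=\sqrt{R^2-y^2},\qquad I_0(y):=\int_y^Rp_0,\qquad I(y):=\int_y^{y_+}\sqrt Q=\tfrac23z^{3/2}.
\]
In this range $p_0^{-1}$ and $p_0''$ are $\tO(R^{-1})$. We claim that
\begin{equation}\label{phase}
I-I_0=\tfrac12\sqrt R\,S+\vartheta+\tO(R^{-1/2}),\qquad
\vartheta:=\frac y{p_0(y)}\Big(\psi_k+\tfrac12\langle g^2\rangle\Big).
\end{equation}
Write $y=Y+\mu(Y)$, so that $\mu(Y)=g(y)$. The periodic function $\mu$ has mean $\langle g(1-g')\rangle=0$, and we let $\mu_1$ be its primitive of mean zero. By \eqref{dk},
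\[
\mu'(Y)=\sum_{p\ne0}d_k(p)e^{ip(\varphi-|k|Y)},\qquad
I(y)=I_0(Y)+\int_Y^Rp_0\,\mu' .
\]
For each $p$, move the last integral onto the two vertical half-lines issuing from $Y$ and from $R$ along which the exponential decays.

On the half-line from $R$, use $p_0(R-\sigma)=\sqrt{2R\sigma}\,(1+O(|\sigma|/R))$. The contribution is
\[
\sqrt{2R}\,\Gamma(\tfrac32)\sum_{p\ne0}\frac{d_k(p)e^{ip(\varphi-|k|R)}}{(-ip|k|)^{3/2}}+O(R^{-1/2})=\tfrac12\sqrt R\,S+O(R^{-1/2}).
\]
On the half-line from $Y$, we still have $p_0''=\tO(R^{-1})$. Expanding $p_0$ to first order gives the contribution $-p_0\mu+p_0'\mu_1+\tO(R^{-1})$, evaluated at $Y$. On the other hand,
\[
I_0(y)=I_0(Y)-p_0(Y)\mu-\tfrac12p_0'(Y)\mu^2+\tO(R^{-1}).
\]
Since $p_0'(Y)=-y/p_0(y)+\tO(R^{-1})$, the claim reduces to the identity
\[
\mu_1+\tfrac12\mu^2=-\psi_k-\tfrac12\langle g^2\rangle .
\]
Both sides have $y$-derivative $g$, and both have mean $\frac12\langle g^2\rangle$ with respect to $dY=(1-g')\,dy$. This proves \eqref{phase}.

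\smallskip
\emph{Step 3: proof of \textup{(b)}.}
If $f=(|\xi|^2-1)f_1$ with $f_1\in\cS$, then \eqref{right} gives
\[
\Op(f)=R^{-2}\Op(f_1)(H_k-R^2)+\tO(R^{-1}),
\]
and likewise with $|P|^2$ in place of $H_k$. Such symbols act negligibly on $v$ and on $h_n\otimes V$. We may therefore discard the part of $f$ where $\big||\xi|^2-1\big|\gtrsim\delta^2$, and assume that $\nu\wedge\xi\le1-\delta^2/8$ on its support.

Take a cutoff $\kappa_1$ supported in $[\frac12,1-\delta^2/16]$ and equal to $1$ on $[\frac34,1-\delta^2/8]$. Put
\[
h^\pm:=\kappa_1(y/R)\,(2\pi p_0)^{-1/2}e^{\pm i(I_0-\pi/4)} .
\]
By \eqref{airy}, \eqref{hermite} and \eqref{phase}, up to negligible vectors,
\[
\kappa_1(y/R)h_n=h^++h^-,\qquad
\kappa_1(y/R)v=e^{i\vartheta}h^+\otimes\gamma^++e^{-i\vartheta}h^-\otimes\gamma^- .
\]
The operator $R^{-1}(\nu\cdot P\mp p_0(y))$ maps both $h^\pm$ and $e^{\pm i\vartheta}h^\pm$ to $\tO(R^{-1})$. Consider a symbol in $\cS$, supported in the support of $f$, which vanishes on the arc
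\[
\nu\cdot\xi=\pm\sqrt{1-(\nu\wedge\xi)^2}.
\]
It is divisible in $\cS$ by the difference of the two sides, so it acts negligibly on these two functions.

Suppose that $\nu\cdot\xi\ge\delta$ on the support of $f$. Then the terms with $h^-$ disappear. After a cutoff in $y/R$, multiplication by $e^{i\vartheta}$ is the quantisation of a symbol in $\cA$ which depends only on $k\cdot x$ and $\nu\wedge\xi$. This symbol equals $e^{i\Phi_k}$ on the arc with the sign $+$, so the product rule gives (b). The other sign is treated in the same way.

\smallskip
\emph{Step 4: proof of \textup{(c)}.}
Use a partition of unity to write $f=f_++f_-+f_0$, where $\pm\nu\cdot\xi\ge\delta$ on the support of $f_\pm$ and $|\nu\cdot\xi|\le2\delta$ on that of $f_0$. By (b) and Lemma \ref{calculus}, $\|\Op(f_\pm)v\|^2\lesssim\delta$. As at the start of Step 3, we may multiply $f_0$ by a cutoff to $|\nu\wedge\xi-1|\le20\delta^2$. It remains to note that $\|\Op(f_0)\|\lesssim1$ and that, by \eqref{v0},
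\[
\int_{|y-R|\le20\delta^2R}|v_0|^2\,dy\lesssim\delta. \qedhere
\]
\end{proof}

\subsection{Construction of quasimodes}\label{sec:quasi}

\begin{proposition}\label{quasi}
Let $t$ range over a bounded set. To each unit vector $\gamma$ with $e^{i\pi t}M(R)\gamma=\gamma$ one can associate a smooth section $u_{t,\gamma}$ such that, uniformly,
\begin{gather}
\|(H-R^2-t)u_{t,\gamma}\|=o(1),\label{q1}\\
(u_{t,\gamma},u_{t',\gamma'})=\frac{(\gamma,\gamma')}{2\pi}\int_{\theta_1}^{\theta_1+2\pi}e^{-i(t-t')\theta/2}\,d\theta+o(1),\label{q2}
\end{gather}
where $\theta_1$ depends only on $R$.
\end{proposition}

\begin{proof}
List the primitive vectors of length at most $K$ as $k_1,\dots,k_J$, by increasing argument, so that $J\lesssim K^2$. Put $\theta_j=\arg k_j+\pi/2$, and extend this sequence by $\theta_{j+J}=\theta_j+2\pi$. Then
\[
K^{-2}\lesssim\theta_{j+1}-\theta_j=o(1).
\]
Let $\sigma_j$ be a smooth function which increases from $0$ to $1$ across the middle third of $(\theta_j,\theta_{j+1})$, with $\sigma_{j+J}(\theta)=\sigma_j(\theta-2\pi)$. Fix $\varrho\in C_c^\infty(\frac78,\frac98)$ with $\varrho(1)=1$. For $1\le j\le J$, set
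\[
c_j(\xi):=(\sigma_{j-1}-\sigma_j)(\theta)\,\varrho(|\xi|)\,e^{-it\theta/2},\qquad
\Phi:=\frac12\sum_{i=1}^J\Phi_{k_i},\qquad \Psi_j:=\Phi-\Phi_{k_j},
\]
using in $c_j$ the branch of $\theta$ near $\theta_j$. Each line $\R k_i$ contributes once to $\Phi$. Hence $\Psi_j$ is smooth on the support of $c_j$, which lies in $U_{k_j}$, and each of its derivatives is bounded there by a power of $K$.

Put $\gamma_0=\gamma$ and $\gamma_j=D_{k_j}(R)^{-1}\gamma_{j-1}$, so that
\begin{equation}\label{close}
\gamma_J=M(R)^{-1}\gamma=e^{i\pi t}\gamma_0 .
\end{equation}
Let $v_j$ be given by Lemma \ref{passage} for $k=k_j$ and $\gamma^+=\gamma_{j-1}$.

\smallskip
\emph{Step 1: intertwining $H$ and $H_{k_j}$.}
Apply \eqref{left} and \eqref{right} to $e^{i\Psi_j}c_j$. The terms of order $R^2$ cancel, and so do those of order $R$, by the first identity in \eqref{transport}. We obtain
\[
H\Op(e^{i\Psi_j}c_j)-\Op(e^{i\Psi_j}c_j)H_{k_j}=\Op\big(e^{i\Psi_j}(2i\partial_\theta c_j+W_j)\big)+\tO(R^{-1}),
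\]
where
\begin{align*}
W_j={}&\big(|\nabla_x\Psi_j-a|^2-|a_{k_j}|^2-2\partial_\theta\Psi_j-i\Delta_x\Psi_j\big)c_j\\
&+2\big(c_j\nabla_\xi\Psi_j-i\nabla_\xi c_j\big)\cdot\nabla_x(a_{k_j}\cdot\xi).
\end{align*}
This is a trigonometric polynomial in $x$ with frequencies $|l|\le2K$. Its mean is zero, by the second identity in \eqref{transport} and the orthogonality of frequencies on different lines. Moreover, $e^{i\Psi_j}c_j$ and $e^{i\Psi_j}W_j$ have $C^5$ norms $O(K^{C_0})$ for a fixed $C_0$.

Put $\eta=K^{-2C_0-8}$. Choose a cutoff $0\le\zeta(\theta)\le1$ which equals $1$ within $\eta$ of the directions orthogonal to some $l\in\Lambda^*$ with $0<|l|\le2K$, and which is supported within $2\eta$ of them. Its integral is $O(K^2\eta)$. The product rule and Lemma \ref{passage}(c) give
\begin{equation}\label{small}
\sum_{j=1}^J\Big(\|\Op(e^{i\Psi_j}W_j\zeta)v_j\|+\|\Op(e^{i\Psi_j}c_j\zeta)v_j\|\Big)\lesssim K^{2+C_0}(K^2\eta)^{1/2}=K^{-1}.
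\end{equation}
We remove the rest of $W_j$ with the corrector
\[
r_j:=-(1-\zeta)\sum_{l\ne0}\frac{\widehat W_j(l,\xi)}{2\,l\cdot\xi}\,e_l\in\cS,
\]
which solves $2i\xi\cdot\nabla_xr_j=(1-\zeta)W_j$. For $f_j:=e^{i\Psi_j}(c_j+r_j/R)$, the same computation yields
\begin{equation}\label{intertwine}
(H-t)\Op(f_j)-\Op(f_j)H_{k_j}
=\Op\Big(e^{i\Psi_j}\big(2i(\sigma_{j-1}'-\sigma_j')\varrho e^{-it\theta/2}+\zeta W_j\big)\Big)+\tO(R^{-1}).
\end{equation}

\smallskip
\emph{Step 2: gluing.}
Define $u_{t,\gamma}:=\sum_{j=1}^J\Op(f_j)v_j$. We have $k_j\cdot\xi>0$ on the support of $\sigma'_{j-1}$, and $k_j\cdot\xi<0$ on that of $\sigma_j'$. By \eqref{small}, \eqref{intertwine} and Lemma \ref{passage}(a),(b),
\[
(H-R^2-t)u_{t,\gamma}=2i\sum_{j=1}^J(X_{j-1}-X_j)+o(1),\qquad
X_j:=\Op\big(\sigma_j'\varrho e^{i\Phi-it\theta/2}\big)(h_n\otimes\gamma_j).
\]
The symbol in $X_J$ is $e^{-i\pi t}$ times the symbol in $X_0$. Thus $X_J=X_0$ by \eqref{close}, and \eqref{q1} follows.

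In the same way, \eqref{close}, \eqref{small} and Lemma \ref{passage}(b) give
\[
u_{t,\gamma}=\sum_{j=1}^J\Op\big(\mathbf 1_{(\theta_j,\theta_{j+1})}(1-\zeta)\varrho e^{i\Phi-it\theta/2}\big)(h_n\otimes\gamma_j)+o(1).
\]
These symbols belong to $\cS$ and have disjoint supports. In an inner product the factors $e^{i\Phi}$ cancel, and $(\gamma_j,\gamma_j')=(\gamma,\gamma')$. Hence \eqref{q2} follows from \eqref{mean}.
\end{proof}

\subsection{End of the proof of Theorem \ref{rule}}
Let $\Delta_n(\phi)$ be the difference inside the absolute value in the theorem. We may assume that $\phi\ge0$.

Choose an orthonormal eigenbasis of the truncated monodromy matrix. Consider all the pairs $(t,\gamma)$ of Proposition \ref{quasi} with $\gamma$ in this basis and $t$ in the support of $\phi$. Their number is bounded. If two of them share the same $\gamma$, then $t-t'\in2\Z$. So \eqref{q2} shows that the Gram matrix of the $u_{t,\gamma}$ tends to the identity. By \eqref{q1},
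\[
\Tr\phi(H-R^2)\ge(1-o(1))\sum_{(t,\gamma)}\big(\phi(H-R^2)u_{t,\gamma},u_{t,\gamma}\big)=\sum_{(t,\gamma)}\phi(t)-o(1).
\]
The truncation errors are $o(1)$, so for the original field we get
\begin{equation}\label{lower}
\Delta_n(\phi)\ge-o(1).
\end{equation}

Now take $\phi_0\in C_c(\R)$ such that $\phi_0\ge\phi$ and $\sum_{i\in\Z}\phi_0(\cdot+2i)$ is a constant $c$. The sum of $\phi_0$ over any $Z(M)$ is $cN$. By Weyl's law, $H$ has $NT+o(T)$ eigenvalues below $2T$. Hence $\sum_{n\le T}\Delta_n(\phi_0)=o(T)$. Applying \eqref{lower} to $\phi$ and to $\phi_0-\phi$ gives $|\Delta_n(\phi)|\le\Delta_n(\phi_0)+o(1)$. Summing over $n\le T$ proves the theorem. \qed

\section{Proof of the main results}\label{sec:main}

\subsection{The monodromy of $\cL_\alpha$}
After a dilation by $\sqrt N$, the operator $H=\cL_\alpha/N$ has mean field $1$. Its dual lattice consists of the vectors
\[
[r,j]:=N^{-1/2}(r,2\pi j),\qquad r,j\in\Z,
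\]
and its field is
\[
B=1+\sum_{j\ge1}\eps_j\big(\sin([1,j]\cdot x)+\sin([-1,j]\cdot x)\big),\qquad \eps_j:=\frac1{4\,j!}.
\]
So $D_k=1$ unless $k=[\pm1,\pm j]$ with $j\ge1$. These four vectors have the same length
\[
\omega_j:=N^{-1/2}\sqrt{1+4\pi^2j^2}.
\]
Since $\pi^2$ is irrational, $\omega_j/\omega_{j'}$ is irrational for $j\ne j'$.

For $k=[r,\pm j]$ with $|r|=1$, we have $G_k(t)=\mp\eps_j\cos t$. In terms of Bessel functions,
\begin{equation}\label{bessel}
d_k(p)=(\pm i)^pJ_p(p\eps_j),\qquad |d_k(p)|\le(e\eps_j/2)^{|p|},\qquad J_1(\eps_j)\ne0 .
\end{equation}
The bound comes from $|J_p(s)|\le|s/2|^p/p!$ for $p\ge1$ and $s$ real.

In the original coordinates,
\[
w_{[N,0]}u(x)=e^{iNx_1}u(x_1,x_2+1),\qquad w_{[0,N]}u(x)=u(x_1-2\pi,x_2).
\]
By \eqref{bc}, these operators are the scalars $e^i$ and $e^{-i\alpha}$. Together with \eqref{ccr}, this shows that
\begin{equation}\label{spec}
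\text{every eigenvalue of $w_{[r,j]}$ is $e^{i(r-j\alpha)/N}$ times a root of unity.}
\end{equation}

Let $A(R)$ be the ordered product of the $D_k(R)$ over $0<\arg k<\pi$.

\begin{lemma}\label{symmetry}
If $\alpha\in\{0,\pi\}$, then \eqref{Theta} induces an antiunitary map $\Theta$ of $V$ such that $\Theta^2=e^{i\alpha}$ and
\[
M(R)=A(R)\,\Theta A(R)^{-1}\Theta^{-1}.
\]
\end{lemma}

\begin{proof}
The map \eqref{Theta} anticommutes with $P_1$ and commutes with $P_2$. It therefore preserves the lowest Landau level $h_0\otimes V$, which we identify with $V$. Let $k=[\pm1,j]$ and let $k'=[\pm1,-j]$ be its reflection. Then $\Theta e_k\Theta^{-1}=-e_{-k'}$, and so $\Theta w_k\Theta^{-1}=-w_{k'}^{-1}$. Thus $w_k\gamma=z\gamma$ implies $w_{k'}\Theta\gamma=-z\Theta\gamma$. By \eqref{bessel}, $S_{k'}(-z)=S_k(z)$. It follows that $D_{k'}=\Theta D_k^{-1}\Theta^{-1}$. To conclude, note that $k\mapsto k'$ reverses the order of the arguments.
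\end{proof}

\subsection{The key property of the monodromy}

\begin{proposition}\label{haar}
Let $X=A$ if $\alpha\in\{0,\pi\}$, and let $X=M$ if $\alpha=1$. Then the sequence $X(R_n)$ is equidistributed in $\mathrm{PU}(N)$ for the Haar measure.
\end{proposition}

Fix a non-trivial irreducible unitary representation $\varpi$ of $\mathrm{PU}(N)$, and extend its differential complex linearly to all $N\times N$ matrices. Let $\Pi_k$ be the orthogonal projector onto $\ker d\varpi(w_k)$.

\begin{lemma}\label{angle}
There is $\rho<1$, depending only on $\varpi$, such that $\|\Pi_k\Pi_l\|\le\rho$ for every positively oriented basis $k,l$ of $\Lambda^*$.
\end{lemma}

\begin{proof}
The norm does not change if we replace $w_k$ and $w_l$ by the two matrices in \eqref{clock}. The $E_{q+1,q}$ are eigenvectors for the adjoint action of the first matrix, with the distinct eigenvalues $\omega^q(\omega-1)$. So the complex Lie algebra generated by the two matrices contains each $E_{q+1,q}$, and therefore contains $\mathfrak{sl}_N(\C)$. A vector in both kernels is thus invariant under $\varpi$, and must be zero. In finite dimension, this gives $\|\Pi_k\Pi_l\|<1$.
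\end{proof}

\begin{proof}[Proof of Proposition \ref{haar}]
By the Peter--Weyl theorem and a dyadic decomposition, it suffices to show that the mean of $\varpi(X(R_n))$ over $L\le R_n<2L$ tends to $0$ as $L\to\infty$.

Let $j_L$ be the least integer with $j_L!\ge L$, so that $j_L=o(\log L)$. By \eqref{bessel}, omitting the factors with $j>j_L$ changes $X(R)$ by $O(L^{-1/2})$.

For each remaining $k$, let $z_k=(z_{k,1},\dots,z_{k,N})$ be the eigenvalues of $w_k$. Decompose $\varpi$ into weight spaces for the matrices which are diagonal in the eigenbasis of $w_k$. Denote the orthogonal projectors by $\Pi_{k,\mu}$, where $\mu$ runs over a finite subset of $\Z^N$ which depends only on $\varpi$. Then
\[
\varpi(D_k(R))=\sum_\mu e^{i\sqrt Rf_{k,\mu}(R)}\Pi_{k,\mu},\qquad
f_{k,\mu}(R):=\sum_{q=1}^N\mu_qS_k\big(e^{-i|k|R}z_{k,q}\big),
\]
and $\Pi_k$ is the sum of the $\Pi_{k,\mu}$ with $\mu\cdot z_k=0$. Multiplying out gives at most $(\dim\varpi)^{4j_L}=L^{o(1)}$ terms
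\begin{equation}\label{terms}
e^{i\sqrt Rf(R)}\prod_k\Pi_{k,\mu^k},\qquad f=\sum_kf_{k,\mu^k}.
\end{equation}
Fix an integer $s\ge1$ and put $\mathcal K:=\{[1,j]:2\le j\le2s+1\}$. We divide the terms into two groups.

\smallskip
\emph{Terms with $\mu^k\cdot z_k=0$ for all $k\in\mathcal K$.}
Their sum is the ordered product in which $\varpi(D_k)$ is replaced by $\Pi_k\varpi(D_k)\Pi_k$ for each $k\in\mathcal K$. The vectors $[1,j]$ and $[1,j+1]$ form a positively oriented basis, and their factors are adjacent in the product. By Lemma \ref{angle}, this sum has norm at most $\rho^s$ for every $R$.

\smallskip
\emph{Terms with $\mu^k\cdot z_k\ne0$ for some $k=[1,j]\in\mathcal K$.}
The function $f$ is an absolutely convergent series in the exponentials $e^{-ip\omega_{j'}R}$, $p\ne0$. Since the lengths are pairwise incommensurable, the coefficient of $e^{-i\omega_jR}$ is
\begin{equation}\label{coef}
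\frac{i\sqrt{2\pi}\,J_1(\eps_j)}{(-i\omega_j)^{3/2}}\sum_{|l|=\omega_j}\pm\,\mu^l\cdot z_l,
\end{equation}
where $l$ runs over the vectors which occur in $X$.

If $\alpha\in\{0,\pi\}$, there are two such vectors. By \eqref{spec}, their terms are algebraic multiples of $e^{i/N}$ and $e^{-i/N}$. If $\alpha=1$, there are four. Their terms are algebraic multiples of the numbers $e^{i(\pm1\pm j)/N}$, whose exponents are distinct because $j\ge2$. The Lindemann--Weierstrass theorem \cite[Theorem 1.4]{Baker} states that exponentials of distinct algebraic numbers are linearly independent over the algebraic numbers. Hence \eqref{coef} is not zero. It takes only finitely many values for given $s$ and $\varpi$, so it is bounded away from zero.

By \eqref{bessel}, all the functions $f$ are holomorphic and uniformly bounded on $|\operatorname{Im}R|<1/100$, and the coefficients of $f'$ are dominated by a fixed summable family. Consequently the mean of $f'(R)e^{i\omega_jR}$ over an interval $I$ tends to $-i\omega_j$ times \eqref{coef} as $|I|\to\infty$, uniformly in $f$ and in the position of $I$. So Lemma \ref{expsum} applies, with constants which depend only on $s$ and $\varpi$. Each term in this group has mean $O(L^{-c})$, and their sum has mean $O(L^{-c+o(1)})$.

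\smallskip
The upper limit of the norm of the mean of $\varpi(X(R_n))$ is therefore at most $\rho^s$. We conclude by letting $s\to\infty$.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}\label{sec:end}
Choose $n$ uniformly in $\{0,\dots,T\}$ and, independently, $s$ uniformly in $[0,2)$. Then $E=R_n^2+s$ is uniformly distributed in $[1,2T+3)$, and
\[
Z(M(R_n))-s=Z\big(e^{i\pi s}M(R_n)\big).
\]
Theorem \ref{rule} and dominated convergence in $s$ give, for every $\phi\in C_c(\R)$,
\begin{equation}\label{L1}
\Tr\phi(H-E)-\sum_{t\in Z(e^{i\pi s}M(R_n))}\phi(t)\longrightarrow0\quad\text{in }L^1 .
\end{equation}

Let $U$ be Haar distributed in $\mathrm U(N)$. If $\alpha=1$, Proposition \ref{haar} shows that $e^{i\pi s}M(R_n)$ converges in law to $U$. Suppose now that $\alpha\in\{0,\pi\}$. Multiplying $A$ by a unimodular scalar multiplies $A\Theta A^{-1}\Theta^{-1}$ by the square of that scalar. So Proposition \ref{haar} and Lemma \ref{symmetry} show that $e^{i\pi s}M(R_n)$ converges in law to $U\Theta U^{-1}\Theta^{-1}$. These are the three ensembles of Section \ref{sec:circle}.

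The map $M\mapsto Z(M)$ is continuous for the vague topology, and \eqref{dyson} is invariant under complex conjugation. Hence \eqref{L1} gives the first assertion of the theorem, once we rescale and, for $\alpha=\pi$, halve the multiplicities.

For the second assertion, let $g$ be bounded and continuous, and let $\phi\in C_c(\R)$ be non-negative with integral $1$. For a configuration $(t_i)$ listed in increasing order with multiplicity, consider
\[
\sum_i\phi(t_i)\,g(t_{i+1}-t_i).
\]
This functional is vaguely continuous at every configuration which is unbounded above. It is dominated by $\|g\|_\infty\sum_i\phi(t_i)$, which by \eqref{L1} differs from a uniformly bounded variable by $o(1)$ in $L^1$. So its expectation for the process $(\ell_j-\tau)$ converges to its expectation for $\Xi_{\beta,m}$, which is $\int g\,d\mu_{\beta,m}$. Since $\ell_j\sim j$, the former expectation equals $T^{-1}\sum_{j\le T}g(\ell_{j+1}-\ell_j)+o(1)$. This proves Theorem \ref{main}. \qed

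\subsection{Proof of Proposition \ref{trig}}
If $B$ is a trigonometric polynomial, only finitely many $D_k$ differ from $1$. Each $d_k(p)$ decays exponentially in $|p|$, because $t+G_k(t)$ is an analytic diffeomorphism. For any finite-dimensional unitary representation $\varpi$ of $\mathrm U(N)$, the matrix $\varpi(M(R))$ is therefore a fixed finite sum of terms \eqref{terms}.

Each $f$ has only non-zero frequencies. So it either vanishes identically or, as above, satisfies the hypotheses of Lemma \ref{expsum}. The Ces\`aro means of $\varpi(M(R_n))$ thus converge, and $M(R_n)$ has a limiting distribution. The argument of Section \ref{sec:end} then applies. \qed

\appendix

\section{Airy, Hermite and Laguerre functions}

The Airy function satisfies $\Ai''(z)=z\Ai(z)$ and $|\Ai'(z)|\lesssim(1+|z|)^{1/4}$ on $\R$. Moreover,
\begin{equation}\label{airy}
\begin{gathered}
|\Ai(z)|\lesssim|z|^{-1/4}\qquad(z\in\R),\\
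\Ai(-z)=\pi^{-1/2}z^{-1/4}\Big(\cos\big(\tfrac23z^{3/2}-\tfrac\pi4\big)+O(z^{-3/2})\Big)\qquad(z\ge1).
\end{gathered}
\end{equation}
Let $R^2=2n+1$ and $I_0(y)=\int_y^R\sqrt{R^2-s^2}\,ds$. Uniformly for $0\le y\le R-1$, the normalised Hermite function satisfies
\begin{equation}\label{hermite}
h_n(y)=\sqrt{2/\pi}\,(R^2-y^2)^{-1/4}\Big(\cos\big(I_0(y)-\tfrac\pi4\big)+O\big(I_0(y)^{-1}\big)\Big).
\end{equation}
For these facts, see \cite[Chapter 11]{Olver}.

The diagonal matrix coefficients of the Hermite functions are Laguerre functions \cite{Folland}. Combining this with Hilb's formula \cite[Theorem 8.22.4]{Szego}, we get, uniformly for $|\eta|\le R$,
\begin{equation}\label{hilb}
(e^{i\eta\cdot P/R}h_n,h_n)=e^{-|\eta|^2/4R^2}L_n\Big(\frac{|\eta|^2}{2R^2}\Big)=J_0(|\eta|)+O(R^{-3/2}).
\end{equation}

\section{An exponential sum}

\begin{lemma}\label{expsum}
Let $f$ be real on $\R$, and holomorphic with $|f|\le C_1$ on $|\operatorname{Im}R|<c_1$. Suppose that $\sup_I|f'|\ge c_2>0$ for every real interval $I$ of length $C_2$. Then, for $L\ge1$,
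\[
\Big|\sum_{L\le R_n<2L}e^{i\sqrt{R_n}f(R_n)}\Big|\le CL^{2-c},
\]
where $C,c>0$ depend only on $c_1,c_2,C_1,C_2$.
\end{lemma}

\begin{proof}
The class of such functions is invariant under real translations. We first claim that there is an integer $p$, depending only on the class, such that
\[
\max_{1\le i\le p}|f^{(i)}(R)|\ge1/p\qquad\text{for all }R\in\R .
\]
Otherwise, Montel's theorem would give a limit of functions in the class whose derivatives all vanish at $0$. This limit would be constant, which contradicts the hypothesis on $f'$.

By Cauchy's estimates, each unit interval splits into a bounded number of intervals on which one of $f',\dots,f^{(p)}$ has modulus at least $1/2p$. If $|g^{(i)}|\ge1$ on an interval for some $i\geq1$, then the set $\{|g|\le\delta\}$ in that interval has measure $O_i(\delta^{1/i})$ \cite{CCW}. So, for $0<\delta<1$,
\begin{equation}\label{sublevel}
\big|\{R\in[L,2L]:|f'(R)|\le\delta\}\big|\lesssim L\delta^{1/p}.
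\end{equation}

Regard $\varphi(n)=\sqrt{R_n}f(R_n)$ as a function of a real variable. Since $dR_n/dn=1/R_n$,
\[
\varphi'(n)=R_n^{-1/2}f'(R_n)+O(L^{-3/2}),\qquad \varphi''(n)=O(L^{-3/2}).
\]
Cut the range of $n$, which has length $\asymp L^2$, into blocks of length $\asymp L^{2/3}$. On each block, $\varphi$ is affine up to $O(L^{-1/6})$.

If $|f'(R_n)|\ge L^{-1/12}$ at the first point of a block, then summing a geometric series shows that the mean of $e^{i\varphi}$ over the block is $O(L^{-1/12})$. Otherwise $|f'|\lesssim L^{-1/12}$ on the whole block, because $R_n$ varies there by $O(L^{-1/3})$. By \eqref{sublevel}, the proportion of such blocks is $O(L^{-1/(12p)})$. This proves the lemma.
\end{proof}

\end{document}
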